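\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks[2]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\dx}{\partial_x}
\newcommand{\dt}{\partial_t}
\newcommand{\be}{\beta}
\newcommand{\ta}{\theta}
\newcommand{\les}{\lesssim}
\newcommand{\cj}{\overline}
\newcommand{\wt}{\widetilde}
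\newcommand{\op}{\mathrm{op}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\step}[2]{\medskip\noindent\underline{$\bullet$ \textbf{Step #1:} #2}\par\smallskip\noindent}

\begin{document}
\baselineskip=14pt

\title[Conjugacy of INLS and cubic NLS]{A global conjugacy between the intermediate and the cubic nonlinear Schr\"odinger equations on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the intermediate nonlinear Schr\"odinger equation (INLS), at any finite depth, is conjugate to the cubic nonlinear Schr\"odinger equation (NLS). That is, we construct a real-analytic, mass-preserving diffeomorphism which carries the solutions of NLS onto those of INLS. In the defocusing case, it is defined on the whole scaling-critical space $L^2(\R)$. In the focusing case, it is defined below the mass $2\pi$ and has no continuous extension to that threshold. The map is the flow of an ordinary differential equation in which the depth plays the role of time.

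As applications, we show that in shallow water every solution of INLS is approximated for all time by a solution of NLS, and we obtain large-data modified scattering for the defocusing INLS. We also deduce large-data global well-posedness in $L^2(\R)$ and, at finite depth, the equicontinuity conjecture of Chapouto, Forlano, and Laurens.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the intermediate nonlinear Schr\"odinger equation (INLS)
\begin{equation}\label{INLS}
\dt u+i\dx^2u=\be u(1+i\TT_h)\dx(|u|^2),\qquad u|_{t=0}=u_0,
\end{equation}
for a function $u:\R\times\R\to\C$. Here $0<h<\infty$, $\be\in\R\setminus\{0\}$, and
\[
\TT_hf(x)=\frac1{2h}\,\mathrm{p.v.}\int_\R\coth\Big(\frac{\pi(x-y)}{2h}\Big)f(y)\,dy .
\]
Pelinovsky \cite{Pel} obtained \eqref{INLS} as an envelope equation for internal waves in a fluid of depth $h$, and Pelinovsky--Grimshaw \cite{PG} showed that it is completely integrable. The equation is defocusing for $\be>0$ and focusing for $\be<0$. The mass $\|u\|_{L^2}^2$ is conserved. It is also invariant under the scaling $u\mapsto\lambda^{-1/2}u(\lambda^{-2}t,\lambda^{-1}x)$, $h\mapsto\lambda h$, so $L^2(\R)$ is the critical space.

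The equation has two formal limits. As $h\to\infty$, it becomes the continuum Calogero--Moser equation (CCM). As $h\to0$ with $\mu:=\be/h$ fixed, the symbol $ih\xi(1+\coth h\xi)$ of $h(1+i\TT_h)\dx$ tends to $i$, and we arrive at the cubic nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{NLS}
\dt q+i\dx^2q=i\mu|q|^2q .
\end{equation}
This equation has no derivative in its nonlinearity and is subcritical in $L^2(\R)$. For either sign of $\mu$, it generates a global real-analytic flow $S_0(t)$ on $L^2(\R)$, which preserves every $H^k(\R)$; see \cite{Tsu,Caz}.

Much less is known about \eqref{INLS}. De Moura \cite{deM} developed the theory in $H^1(\R)$, and de Moura--Pilod \cite{dMP} proved local well-posedness in $H^s(\R)$ for $s>\frac12$. Chapouto--Forlano--Laurens lowered this to $s>\frac14$ in \cite{CFL1}, where they also found a scalar Lax pair, and then to $s>0$ in \cite{CFL2}. Their solutions are global when the mass is small. They showed that smallness can be replaced by the bound $\|u_0\|_{L^2}^2<M^*$, where $M^*$ is the mass below which the flow preserves $L^2$-equicontinuity, and they conjectured that $M^*=\infty$ in the defocusing case. Hadama \cite{Had} proved global well-posedness for small data in $L^2(\R)$. For CCM restricted to the Hardy space, the theory is more advanced. G\'erard--Lenzmann \cite{GL} identified the focusing mass threshold $2\pi$ (for $\be=-1$), Killip--Laurens--Vi\c san \cite{KLV} proved critical global well-posedness, and scattering is studied in \cite{Chen,KLMV}.

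We show here that the relation between \eqref{INLS} and \eqref{NLS} is not only asymptotic. At every finite depth, and for large data, the two equations are \emph{the same dynamical system} written in different coordinates. The phase space is
\[
\OO:=\{u\in L^2(\R):\be\|u\|_{L^2}^2>-2\pi\}.
\]
This is all of $L^2(\R)$ in the defocusing case and an open ball in the focusing case. Our estimates are uniform on the following sets.

\begin{definition}
A bounded set $Q\subseteq\OO$ is \emph{admissible} if $\inf_{u\in Q}\be\|u\|_{L^2}^2>-2\pi$ and $Q$ is equicontinuous, meaning that $\sup_{u\in Q}\|u(\cdot+y)-u\|_{L^2}\to0$ as $y\to0$.
\end{definition}

Compact subsets of $\OO$ are admissible. When $\be>0$, so are bounded subsets of $H^s(\R)$ for any $s>0$. Analyticity will always refer to the real linear structure of $L^2(\R)$.

\begin{theorem}[Conjugacy]\label{THM:main}
Let $0<h<\infty$, $\be\ne0$, and $\mu=\be/h$. There is a real-analytic diffeomorphism $\Phi:\OO\to\OO$ with the following properties.

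\smallskip\noindent\textup{(i)} $\Phi$ preserves the mass and commutes with translations and with multiplication by $e^{i(\eta x+\gamma)}$, $\eta,\gamma\in\R$. It restricts to a real-analytic diffeomorphism of $\OO\cap H^k(\R)$ for every $k\in\mathbb N$, and to a bijection of $\OO\cap\mathcal S(\R)$.

\smallskip\noindent\textup{(ii)} Let $I$ be an interval and let $q\in C(I;\OO\cap H^2)\cap C^1(I;L^2)$. Then $q$ solves NLS \eqref{NLS} if and only if $u(t)=\Phi(q(t))$ solves INLS \eqref{INLS}.

\smallskip\noindent\textup{(iii)} $\Phi$ and $\Phi^{-1}$ are Lipschitz on admissible sets and map them to admissible sets. If $Q$ is admissible, $1<p<\infty$, and $0\le s\le1$, then uniformly for $q\in Q$,
\[
\|\Phi(q)\|_{L^p}\sim\|q\|_{L^p},\qquad\|\Phi(q)\|_{H^s}\sim\|q\|_{H^s},\qquad\|x\Phi(q)\|_{L^2}\sim\|xq\|_{L^2}.
\]

\smallskip\noindent\textup{(iv)} If $|\be|\|q\|_{L^2}^2\le\frac12$, then $\|\Phi^{\pm1}(q)-q\|_{L^2}\le4|\be|\|q\|_{L^2}^3$.
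\end{theorem}

We are not aware of an earlier transformation between these two equations, even a formal one. Note that $\Phi$ does not depend on time, and that it acts on the whole critical space with no decay assumption and no condition on the spectrum. In the focusing case, it has no continuous extension to $\cj\OO$; see Remark~\ref{RMK:sharp}.

Theorem~\ref{THM:main} allows results on NLS to be transferred to INLS. We give three examples, starting with the Cauchy problem.

\begin{theorem}[Global well-posedness]\label{THM:GWP}
Define $S(t):=\Phi\circ S_0(t)\circ\Phi^{-1}$ on $\OO$.

\smallskip\noindent\textup{(i)} If $u_0\in\OO\cap H^k(\R)$ for an integer $k\ge2$, then $u(t)=S(t)u_0$ is the unique solution of \eqref{INLS} in $C(\R;H^k)$. Each map $S(t):\OO\to\OO$ is real-analytic, and $u_0\mapsto S(\cdot)u_0$ is locally Lipschitz from $\OO$ to $C([-T,T];L^2)$ for every $T>0$.

\smallskip\noindent\textup{(ii)} If $Q$ is admissible, then so is $\{S(t)u_0:u_0\in Q,\ t\in\R\}$. Moreover, for $0\le s\le1$ and $u_0\in Q$, we have $\sup_{t\in\R}\|S(t)u_0\|_{H^s}\les_{Q,s}\|u_0\|_{H^s}$.

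\smallskip\noindent\textup{(iii)} If $\be>0$ and $Q$ is admissible, then $\|S(t)u_0\|_{L^6_{t,x}(\R^2)}\les_Q\|u_0\|_{L^2}$ for $u_0\in Q$.
\end{theorem}

Thus $S(t)$ is the unique continuous extension to $\OO$ of the flow on smooth data. As in \cite{KLV}, this is what we mean by the solution with $L^2$ data. It agrees with the $H^s$ solutions of \cite{CFL2}, since those are limits of smooth solutions. Part (ii) shows that at every finite depth $M^*=\infty$ for $\be=1$, as conjectured in \cite{CFL2}, and that $M^*\ge2\pi$ for $\be=-1$.

Next, we justify the shallow-water limit, with an error that does not grow in time.

\begin{theorem}[Shallow-water approximation]\label{THM:shallow}
Fix $\mu\ne0$ and $u_0\in L^2(\R)$. Suppose that $|\mu|h\|u_0\|_{L^2}^2\le\frac12$, and let $u_h$ solve \eqref{INLS} with $\be=\mu h$. Then there is a solution $q_h$ of \eqref{NLS} such that
\[
\sup_{t\in\R}\|u_h(t)-q_h(t)\|_{L^2}\le4|\mu|h\|u_0\|_{L^2}^3 .
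\]
In particular, $\|u_h-S_0(\cdot)u_0\|_{C([-T,T];L^2)}=O(h)$ as $h\to0$, for every $T>0$.
\end{theorem}

Finally, we determine the long-time behaviour of large defocusing solutions. Set
\begin{equation}\label{kh}
k_h(\xi):=\tfrac12\big(1+\coth(h\xi)-\tfrac1{h\xi}\big)\in(0,1).
\end{equation}

\begin{theorem}[Modified scattering]\label{THM:scat}
Let $\be>0$, let $u_0\in H^1(\R)$ satisfy $xu_0\in L^2(\R)$, and let $u(t)=S(t)u_0$. Then $\|u(t)\|_{L^p}\les_{u_0,p}t^{\frac1p-\frac12}$ for $2\le p<\infty$ and $t\geq 1$. Moreover, there is $\alpha\in L^2(\R)$ such that
\begin{equation}\label{scat}
\lim_{t\to\infty}\Big\|u(t,x)-t^{-\frac12}e^{-\frac{ix^2}{4t}}\,\alpha\big(\tfrac xt\big)\,e^{i\mu|\alpha(\frac xt)|^2\log t}\Big\|_{L^2_x}=0 .
\end{equation}
If $\alpha_0$ is the profile, in the same sense, of the NLS solution $\Phi^{-1}(u(t))$, then
\begin{equation}\label{profile}
\alpha(y)=\alpha_0(y)\exp\Big(-i\be\int_{-\infty}^yk_h\big(\tfrac{y'-y}2\big)|\alpha_0(y')|^2\,dy'\Big).
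\end{equation}
\end{theorem}

The profile $\alpha_0$ is given explicitly by Deift--Zhou \cite{DZ}. Negative times follow from the symmetry $u(t,x)\mapsto\cj{u(-t,-x)}$.

\subsection{Overview of the proofs}

We fix $\mu$ and regard the equations with $\be=\mu h$, $h\geq 0$, as one family, in which $h=0$ is NLS. The Lax operator of \cite{CFL1} is
\[
L_{h,u}=-i\dx+\be u\Pi_h\cj u,\qquad\Pi_h=\tfrac12(1+i\TT_h),
\]
and it has a limit as $h\to0$. Our main new idea is that the \emph{depth can be changed by an isospectral flow}. We construct a bounded skew-adjoint operator $K_h(u)$ on $L^2(\R)$ such that
\[
\partial_hu=K_h(u)u\quad\Longrightarrow\quad\tfrac d{dh}L_{h,u}=[K_h(u),L_{h,u}].
\]
The map $\Phi$ is the flow of this ordinary differential equation from depth $0$ to depth $h$.

The operator $K_h(u)$ is built from the unitary group of an auxiliary operator
\[
B_{h,u}=-i\dx+\be u\,\ta_h(-i\dx)\,\cj u,\qquad\ta_h(\xi)=\tfrac12(1+\tanh h\xi).
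\]
This is a continuum analogue of the Lax matrix of the hyperbolic Calogero--Moser system. The isospectrality rests on the identity \eqref{addition}, which is a form of Calogero's functional equation \cite{Cal}.

To bound $K_h(u)$ for large data, we need a local smoothing estimate for $e^{-isB_{h,u}}$. We use the positive commutator method of Kato \cite{Kato68}, together with the fact that the commutator of two suitably scaled hyperbolic tangents, of position and of momentum, is positive and of rank one \cite{How,Kato91}. The resulting commutator for $B_{h,u}$ is coercive whenever $u\in\OO$, which is where the number $2\pi$ enters. The same commutator shows that mass cannot concentrate along the depth flow, so that this flow exists globally.

It remains to see that the depth flow commutes with the time evolution. Both act on the pair $(L_{h,u},u)$ by unitary maps whose behaviour at $x=-\infty$ is known. We show that a small NLS potential is determined by this information, using an argument in the spirit of \cite{Kato66}. This proves Theorem~\ref{THM:main}\,(ii) for small data, and analytic continuation removes the smallness.

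Three remarks complete the introduction.

\begin{remark}\label{RMK:sharp}
Let $\be<0$. The NLS soliton $q_\kappa=\sqrt{2/|\mu|}\,\kappa\sech(\kappa x)$ has mass $M=4\kappa/|\mu|$, so it lies in $\OO$ exactly when $\kappa<\frac\pi{2h}$. By Theorem~\ref{THM:main}, $u_\kappa=\Phi(q_\kappa)$ is a Schwartz function and $e^{-i\kappa^2t}u_\kappa$ solves INLS. This solitary wave is orbitally stable in $L^2(\R)$, modulo translations and phases, because $q_\kappa$ is \cite{MP}.

A direct computation gives $L_{0,q_\kappa}q_\kappa=0$, with $L_{0,q}$ as in \eqref{LPB}. By Proposition~\ref{PROP:iso}, $L_{h,u_\kappa}u_\kappa=0$, and so $\dx|u_\kappa|^2=\be|u_\kappa|^2\TT_h(|u_\kappa|^2)$. Multiplying by $x$, integrating, and symmetrising, we find
\[
\iint\Big[\tfrac{\pi(x-y)}{2h}\coth\tfrac{\pi(x-y)}{2h}-1\Big]|u_\kappa(x)|^2|u_\kappa(y)|^2\,dx\,dy=M\Big(\frac{2\pi}{|\be|}-M\Big).
\]
The right-hand side tends to zero as $\kappa\uparrow\frac\pi{2h}$, while the bracket is positive for $x\neq y$. By Fatou's lemma, $u_\kappa$ has no limit in $L^2(\R)$, although $q_\kappa$ does. Hence $\Phi$ has no continuous extension to $\cj\OO$.
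\end{remark}

\begin{remark}
The cubic term in the Taylor expansion of $\Phi$ at the origin is
\[
-i\be\int_0^\infty q(\cdot-s)\,k_h(-i\dx)\big[\cj{q(\cdot-s)}\,q\big]\,ds .
\]
With $k_h$ replaced by $1$, this is the cubic term of the gauge transformation $e^{-i\be\int_{-\infty}^x|q|^2}q$, which underlies \cite{dMP,CFL1,CFL2}. One may therefore view $\Phi$ as an exact gauge transformation which removes the derivative nonlinearity to all orders. There is also a precedent in physics, where flows generated by bilocal charges are used to change the two-body phase shift of an integrable model \cite{BBL,SZ,DDY}. This idea guided our construction, and \eqref{profile} displays such a change. We use no result from those works.
\end{remark}

\begin{remark}
We do not treat $h=\infty$, nor focusing data with $|\be|\|u_0\|_{L^2}^2\ge2\pi$. The papers \cite{CFL1,CFL2,Had} also allow an additional term $i\gamma|u|^2u$ in \eqref{INLS}. Our method needs the Lax pair and does not cover this term.
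\end{remark}

\section{Preliminaries}

\subsection{Notation}

We write $\|\cdot\|$ for the norm of $L^2=L^2(\R)$, $\jb{f,g}=\int\cj fg\,dx$ for its inner product, and $\|\cdot\|_\op$ for the operator norm. We set
\[
D=-i\dx,\qquad\tau_sf=e^{-isD}f=f(\cdot-s),\qquad m_u(\ell)=\sup_{|I|=\ell}\|u\|_{L^2(I)},
\]
where the supremum is over intervals. Inside an operator, a function stands for multiplication by that function. Bernstein's inequality shows that $m_u(\ell)\to0$ as $\ell\to0$, uniformly on bounded equicontinuous sets.

From now on we fix $\mu\ne0$, and we denote the depth in Theorem~\ref{THM:main} by $h_*$. The letter $h$ is a variable in $[0,h_*]$, and $\be$ always means $\mu h$. The set $\OO$ and admissibility are defined using $h_*$. Constants may depend on $\mu$ and $h_*$.

\subsection{Multiplier identities}

For $h>0$, the operators $\Pi=\Pi_h$ and $\ta=\ta_h(D)$ have symbols $(1-e^{-2h\xi})^{-1}$ and $(1+e^{-2h\xi})^{-1}$. Their convolution kernels are, respectively,
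\begin{equation}\label{kernels}
\tfrac12\delta(z)+\tfrac i{4h}\,\mathrm{p.v.}\coth\tfrac{\pi z}{2h}
\qquad\text{and}\qquad
\tfrac12\delta(z)+\tfrac i{4h}\,\mathrm{p.v.}\big(\sinh\tfrac{\pi z}{2h}\big)^{-1}.
\end{equation}
Note that $0<\ta_h<1$, $0<\ta_h'\le\frac h2$, and $\int\ta_h'\,d\xi=1$. Let $J$ be convolution with $\frac i4\sgn$. Recalling \eqref{kh}, we put
\[
\Gamma_h:=h\Pi_h=J+hk_h(D)\quad(h>0),\qquad\Gamma_0:=J .
\]
In particular, $\Gamma_h$ maps $L^1\cap L^2$ to $L^2+L^\infty$.

\begin{lemma}\label{LEM:id}
Let $h>0$.

\noindent\textup{(i)} For $f\in H^1$ and $g\in L^1\cap L^2$,
\begin{equation}\label{fay}
\ta(f\,\Pi g)-(\ta f)\,\Pi g=\ta\big(g\,\cj{\ta\cj f}\big).
\end{equation}
\textup{(ii)} We have $\partial_h(hk_h)=\ta_h*\ta_h'$.

\noindent\textup{(iii)} Let $x_0\in\R$, $F(x)=\frac12\tanh\frac{\pi(x-x_0)}{2h}$, and $\varrho=\sqrt{F'}$. Then
\begin{equation}\label{rankone}
i[\ta,F]=\tfrac1{2\pi}\,\varrho\,\jb{\varrho,\cdot\,}.
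\end{equation}
\end{lemma}

\begin{proof}
Writing both sides in terms of $e^{-2h\xi}$ and $e^{-2h\eta}$, we check that
\begin{equation}\label{addition}
\frac{\ta_h(\xi+\eta)-\ta_h(\xi)}{1-e^{-2h\eta}}=\ta_h(\xi+\eta)\,\ta_h(-\xi).
\end{equation}
This gives \eqref{fay} for Schwartz functions, and the general case follows by density. Integrating \eqref{addition} in $\xi$ gives $(\ta_h*\ta_h)(\eta)=\eta/(1-e^{-2h\eta})$. Its derivative in $\eta$ equals the derivative of $h/(1-e^{-2h\eta})$ in $h$, which proves (ii). Finally, by \eqref{kernels} and the addition formula for $\tanh$, the kernel of $i[\ta,F]$ is
\[
\frac{F(x)-F(y)}{4h\sinh\frac{\pi(x-y)}{2h}}=\frac1{8h}\sech\tfrac{\pi(x-x_0)}{2h}\sech\tfrac{\pi(y-x_0)}{2h}=\frac{\varrho(x)\varrho(y)}{2\pi}.\qedhere
\]
\end{proof}

\subsection{The Lax pair}

For $h\ge0$ and $u\in H^1$, define
\begin{equation}\label{LPB}
L_{h,u}=D+\mu u\Gamma_h\cj u,\qquad B_{h,u}=D+\be u\ta\cj u,\qquad P_{h,u}=iD^2+2i\mu uD\Gamma_h\cj u,
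\end{equation}
with $B_{0,u}=D$. The first two operators are bounded perturbations of $D$, and are self-adjoint with domain $H^1$. By \eqref{kernels}, their difference has kernel $\frac{i\mu}4u(x)\tanh\frac{\pi(x-y)}{4h}\cj{u(y)}$, with $\sgn(x-y)$ in place of the hyperbolic tangent when $h=0$. Hence
\begin{equation}\label{LB}
\|e^{-isL_{h,u}}-e^{-isB_{h,u}}\|_\op\le\tfrac14|\mu||s|\|u\|^2 .
\end{equation}
Since $DJ=\frac12$, the equation
\begin{equation}\label{family}
\dt u=N_h(u):=P_{h,u}u
\end{equation}
is INLS for $h>0$ and NLS for $h=0$.

We use two known facts about \eqref{family}. First, data in $H^\infty$ give rise to local solutions in $C([0,T];H^\infty)$ \cite{dMP,CFL1}. Second, by \cite[Proposition~6.1]{CFL1}, every $u\in H^\infty$ satisfies
\begin{equation}\label{lax}
[P_{h,u},L_{h,u}]=\mu N_h(u)\Gamma_h\cj u+\mu u\Gamma_h\cj{N_h(u)}\quad\text{on }H^\infty .
\end{equation}
This is proved there for $h>0$. The case $h=0$ follows by letting $h\to0$, because $\Gamma_h-\Gamma_0=O(h)$ on every $H^k$.

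\begin{definition}\label{DEF:sim}
For $u_1,u_2\in H^1$, we write $(h_1,u_1)\simeq(h_2,u_2)$ if there is a unitary operator $U$ on $L^2$ such that
\[
Uu_1=u_2,\qquad UL_{h_1,u_1}U^*=L_{h_2,u_2},\qquad\tau_sU\tau_{-s}\to1\ \text{ strongly as }s\to+\infty .
\]
\end{definition}

The last condition says that $U$ tends to the identity at $x=-\infty$. Strong convergence of unitary operators to a unitary limit is preserved by products and adjoints. Hence $\simeq$ is an equivalence relation.

\begin{lemma}\label{LEM:time}
For $j=1,2$, let $u_j\in C([0,T];H^\infty)$ solve \eqref{family} at depth $h_j\ge0$.

\noindent\textup{(i)} The quantity $\|e^{-isL_{h_j,u_j(t)}}u_j(t)-u_j(t)\|$ does not depend on $t$.

\noindent\textup{(ii)} If $(h_1,u_1(0))\simeq(h_2,u_2(0))$, then $(h_1,u_1(t))\simeq(h_2,u_2(t))$ for all $t\in[0,T]$.
\end{lemma}

\begin{proof}
We first drop the index $j$. The operator $P(t)=P_{h,u(t)}$ is a first-order perturbation of $iD^2$, and is skew-adjoint with domain $H^2$. It is $C^1$ in $t$ as a map from $H^2$ to $L^2$. By Kato's theorem \cite{Kato53}, the problem $\dt\UU=P\UU$, $\UU(0)=1$, has a unitary solution which maps $H^2$ onto itself, with $\UU(\cdot)f\in C_tH^2\cap C^1_tL^2$ for $f\in H^2$. By uniqueness, $u(t)=\UU(t)u(0)$.

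By \eqref{lax}, $\frac d{dt}L=[P,L]$ as forms on $H^2$. Thus $\jb{\UU f,L\,\UU g}$ is constant for $f,g\in H^2$. Since $H^2$ is a core, $L(t)=\UU(t)L(0)\UU(t)^*$. This proves (i).

For $f\in H^2$, Duhamel's formula gives
\[
\|(\UU(t)-e^{itD^2})\tau_{-s}f\|\les\int_0^t\|u(t')\|_{L^\infty}\|\cj{u(t')}\,\tau_{-s}e^{it'D^2}f\|_{H^1}\,dt'\to0\quad\text{as }s\to\infty .
\]
Hence $\tau_s\UU(t)\tau_{-s}\to e^{itD^2}$ strongly, and this limit does not depend on $j$. If $U$ realises the equivalence at time $0$, then $\UU_2(t)U\UU_1(t)^*$ realises it at time $t$.
\end{proof}

\section{Estimates for the auxiliary operator}

\subsection{Local smoothing}

We need to make sense of $e^{-isB_{h,u}}$, $s\ge0$, when $u$ is merely in $L^2$. We work in the spaces
\[
\Y=C_b\big(\R_x;L^2_s(\R_+)\big),\qquad\ZZ=L^1\big(\R_x;L^2_s(\R_+)\big),
\]
and extend functions by zero to $s<0$. The Duhamel operator of $\partial_s+\dx$ is
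\[
\II G(s,x)=\int_0^sG(s',x-s+s')\,ds'=\int_{-\infty}^xG(s-x+y,y)\,dy .
\]
Minkowski's inequality, applied to the second formula, gives
\begin{equation}\label{duh}
\|\II G(\cdot,x)\|_{L^2_s}\le\int_{-\infty}^x\|G(\cdot,y)\|_{L^2_s}\,dy,\qquad\sup_{s\ge0}\|\II G(s)\|\le\|G\|_\ZZ .
\end{equation}
By density, $\II$ maps $\ZZ$ into $\Y\cap C([0,\infty);L^2)$. The free wave $\tau_sg$ also lies in $\Y$, with $\|g(x-s)\|_{L^2_s}=\|g\|_{L^2(-\infty,x)}$.

For $u\in L^2$, define an operator on $\Y$ by
\[
\NN_{h,u}v=-i\be\,\II\big(u\,\ta(\cj uv)\big),\qquad\NN_{0,u}=0 .
\]
Since $\|\cj uv\|_{L^2_{s,x}}\le\|u\|\|v\|_\Y$ and $\|uw\|_\ZZ\le\|u\|\|w\|_{L^2_{s,x}}$, its norm is at most $|\be|\|u\|^2$. Moreover, $|\partial_h(h\ta_h)|\le2$, so $\NN_{h,u}$ is Lipschitz in $(h,u)$ on bounded subsets of $[0,h_*]\times L^2$. When $1-\NN_{h,u}$ is invertible, we set
\[
\Lambda(h,u):=\|(1-\NN_{h,u})^{-1}\|_{\Y\to\Y},\qquad W_{h,u}g:=(1-\NN_{h,u})^{-1}(\tau_sg).
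\]
Then $\|W_{h,u}g\|_\Y\le\Lambda(h,u)\|g\|$. If $u\in H^1$, then $(W_{h,u}g)(s)=e^{-isB_{h,u}}g$, because both sides solve the same Duhamel equation in $C([0,\infty);L^2)$.

\begin{proposition}\label{PROP:smooth}
Let $0<\delta\le1$, and suppose that
\begin{equation}\label{coercive}
\|u\|^2\le M\qquad\text{and}\qquad1+\tfrac\be{2\pi}\|u\|^2\ge\delta .
\end{equation}
Then $1-\NN_{h,u}$ is invertible. If $|\be|M\le\frac12$, then $\Lambda(h,u)\le2$. In general, for any $\ell>0$ such that $|\be|\sqrt M\,m_u(\ell)\le\frac12$,
\begin{equation}\label{Lambda}
\Lambda(h,u)\le1+C\delta^{-1}|\be|M\big(1+\tfrac h\ell\big).
\end{equation}
\end{proposition}

\begin{proof}
The case $|\be|M\le\frac12$ follows from the Neumann series. For \eqref{Lambda}, we may assume that $0<\ell\le h$. We prove an a priori bound for $w\in\Y$ in terms of $w_0=(1-\NN_{h,u})w$. The difference $v=w-w_0$ satisfies
\[
v=\II G,\qquad G=-i\be u\ta(\cj uv)+f,\qquad f=-i\be u\ta(\cj uw_0),\qquad\|f\|_\ZZ\le|\be|M\|w_0\|_\Y .
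\]

\step{1}{An averaged bound.}
Let $F\in C^1$ be real and bounded, with $F'\in L^1$. For $S>0$,
\[
\int F|v(S)|^2dx=\int_0^S\!\!\int F'|v|^2\,dx\,ds+2\re\int_0^S\!\!\int F\cj vG\,dx\,ds .
\]
This is clear for smooth compactly supported $G$, and it extends to $G\in\ZZ$ by \eqref{duh}. The first term of $G$ contributes $\be\int_0^S\jb{\cj uv,i[\ta,F]\cj uv}\,ds$ to the right-hand side. Taking $F=1$ therefore gives $\|v(S)\|^2\le2\|v\|_\Y\|f\|_\ZZ$.

Now take $F$ as in Lemma~\ref{LEM:id}\,(iii), so that $|F|\le\frac12$. By \eqref{coercive}, Cauchy--Schwarz, and \eqref{rankone},
\begin{equation}\label{avg}
\delta\int_0^\infty\|\varrho v\|^2ds\le\int_0^\infty\Big(\|\varrho v\|^2+\tfrac\be{2\pi}|\jb{u,\varrho v}|^2\Big)ds\le2\|v\|_\Y\|f\|_\ZZ .
\end{equation}

\step{2}{A pointwise bound.}
For $x_0-\ell\le y\le x_0$, integration along characteristics gives
\begin{align*}
\|v(\cdot,x_0)\|_{L^2_s}&\le\|v(\cdot,y)\|_{L^2_s}+|\be|\,m_u(\ell)\,\|\ta(\cj uv)\|_{L^2_{s,x}}+\|f\|_\ZZ\\
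&\le\|v(\cdot,y)\|_{L^2_s}+\tfrac12\|v\|_\Y+\|f\|_\ZZ .
\end{align*}
We average in $y$ and use \eqref{avg}, noting that $\varrho^2\gtrsim h^{-1}$ on $[x_0-h,x_0]$. Taking the supremum over $x_0$, we obtain
\[
\tfrac12\|v\|_\Y\le\Big(\frac{Ch}{\delta\ell}\|v\|_\Y\|f\|_\ZZ\Big)^{\frac12}+\|f\|_\ZZ .
\]
Hence $\|v\|_\Y\le Ch(\delta\ell)^{-1}\|f\|_\ZZ$, and so $\|w\|_\Y\le\mathrm{RHS}\eqref{Lambda}\cdot\|w_0\|_\Y$.

The same argument gives the same bound for $1-\sigma\NN_{h,u}$, for all $0\le\sigma\le1$. Invertibility follows by the method of continuity.
\end{proof}

\subsection{Non-concentration}

By \eqref{Lambda}, to control $\Lambda$ we must control $m_u$. In this subsection we relate $m_u$ to the modulus of continuity of $s\mapsto e^{-isB_{h,u}}u$. We begin with the easier direction.

\begin{lemma}\label{LEM:short}
For $u\in\OO\cap H^1$ and $s>0$, we have $\|e^{-isB_{h,u}}-\tau_s\|_\op\le|\be|\Lambda(h,u)\|u\|\,m_u(s)$.
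\end{lemma}

\begin{proof}
By Duhamel's formula and Cauchy--Schwarz,
\[
|\jb{f,(e^{-isB_{h,u}}-\tau_s)g}|\le|\be|\Big(\int_0^s\|\cj u\,\tau_{-s'}f\|^2ds'\Big)^{\frac12}\|\cj u\,W_{h,u}g\|_{L^2_{s,x}} .
\]
By Fubini's theorem, the integral is at most $m_u(s)^2\|f\|^2$. The last factor is at most $\|u\|\Lambda(h,u)\|g\|$.
\end{proof}

In the converse direction, it is essential that no bound on $\Lambda$ is assumed.

\begin{lemma}\label{LEM:conc}
Fix $h_1,M,\delta>0$ and a nondecreasing function $\omega$ with $\omega(0+)=0$. Then $m_u(\ell)\to0$ as $\ell\to0$, uniformly over all $h\in[h_1,h_*]$ and $u\in H^1$ which satisfy \eqref{coercive} and
\begin{equation}\label{omega}
\|e^{-isB_{h,u}}u-u\|\le\omega(|s|)\quad\text{for all }s\in\R .
\end{equation}
\end{lemma}

\begin{proof}
Write $B=B_{h,u}$, and allow constants to depend on $h_1$ and $M$. Let $I$ be an interval of length $\ell$ centred at $x_0$, and let $g=\ind_Iu$. With $F$ and $\varrho$ as in Lemma~\ref{LEM:id}\,(iii),
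\[
i[B,F]=\varrho\big(1+\tfrac\be{2\pi}u\jb{u,\cdot\,}\big)\varrho .
\]
Consider the identity
\begin{equation}\label{virial}
\jb{g,[F,e^{-isB}]g}=\int_0^s\jb{e^{i(s-s')B}g,\ i[B,F]\,e^{-is'B}g}\,ds' .
\end{equation}
The left-hand side is $O(\ell)$, because $F=O(\ell)$ on $I$.

By \eqref{kernels}, the kernel of $[\varrho,\ta]$ is bounded by $\frac1{2\pi}\|\varrho'\|_{L^\infty}$. Hence $\|[\varrho,B]\|_\op\les1$, and so
\[
\|(\varrho-\varrho(x_0))e^{-isB}g\|\le\|(\varrho-\varrho(x_0))g\|+\|[\varrho,e^{-isB}]g\|\les\ell+|s| .
\]
In addition, \eqref{omega} gives $\jb{u,e^{-isB}g}=\|g\|^2+O(\omega(|s|))$. We insert these estimates in \eqref{virial} and divide by $s\varrho(x_0)^2=\frac{\pi s}{4h}$. For $0<|s|\le1$, this yields
\[
\jb{g,e^{-isB}g}=-\tfrac\be{2\pi}\|g\|^4+O\big(\tfrac\ell{|s|}+|s|+\omega(|s|)\big).
\]

Now let $n\in\mathbb N$ and $0<s\le\frac1n$, and set $G=\frac1n\sum_{j=1}^ne^{-ijsB}g$. With $E=\frac1n+\frac\ell s+ns+\omega(ns)$, we have
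\[
\|G\|^2=-\tfrac\be{2\pi}\|g\|^4+O(E),\qquad\jb{u,G}=\|g\|^2+O(E).
\]
The inequality $|\jb{u,G}|^2\le\|u\|^2\|G\|^2$ and \eqref{coercive} then give
\[
\delta\|g\|^4\le\big(1+\tfrac\be{2\pi}\|u\|^2\big)\|g\|^4\les E .
\]
We make $E$ arbitrarily small by choosing $n$ large, then $s$ small, and then $\ell$ small.
\end{proof}

\section{The depth flow}

\subsection{The vector field}

For $h>0$ and $v_1,v_2\in\Y$, let
\[
\KK[v_1,v_2]f=\int_0^\infty v_1(s)\,\ta\big(\cj{v_2(s)}f\big)\,ds .
\]
By the Mikhlin theorem and scaling, $\ta_h(D)$ is bounded on $L^p$ for $1<p<\infty$, uniformly in $h$. By the Marcinkiewicz--Zygmund theorem, it is also bounded on $L^p_xL^2_s$. Cauchy--Schwarz in $s$ then gives
\begin{equation}\label{KK}
\|\KK[v_1,v_2]f\|_{L^p}\le C_p\|v_1\|_\Y\|\cj{v_2}f\|_{L^p_xL^2_s}\le C_p\|v_1\|_\Y\|v_2\|_\Y\|f\|_{L^p},\qquad C_2=1 .
\end{equation}
Whenever $1-\NN_{h,u}$ is invertible, and in particular for $u\in\OO$, we define
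\begin{equation}\label{K}
K_h(u):=-i\mu\int_\R\KK[v_\xi,v_\xi]\,\ta_h'(\xi)\,d\xi,\qquad v_\xi:=W_{h,u}(e^{i\xi x}u).
\end{equation}
The map $\xi\mapsto v_\xi\in\Y$ is continuous and bounded, so the integral converges in operator norm.

\begin{lemma}\label{LEM:K}
The operator $K_h(u)$ is skew-adjoint, and is norm continuous in $(h,u)\in(0,h_*]\times\OO$. Moreover, the following hold.

\noindent\textup{(i)} $\|K_h(u)\|_{L^p\to L^p}\le C_p|\mu|\Lambda(h,u)^2\|u\|^2$.

\noindent\textup{(ii)} If $\|u_j\|^2\le M$ and $\Lambda(h,u_j)\le\Lambda_0$ for $j=1,2$, then $\|K_h(u_1)-K_h(u_2)\|_\op\les_{M,\Lambda_0}\|u_1-u_2\|$.

\noindent\textup{(iii)} If $V$ is a translation or multiplication by $e^{i(\eta x+\gamma)}$, then $\Lambda(h,Vu)=\Lambda(h,u)$ and $K_h(Vu)=VK_h(u)V^*$.

\noindent\textup{(iv)} For $f\in L^2$, we have $\|K_h(u)\tau_{-s}f\|\to0$ as $s\to+\infty$.
\end{lemma}

\begin{proof}
Each $\KK[v,v]$ is self-adjoint. For $h>0$, the symbols $\ta_h\in L^\infty$ and $\ta_h'\in L^1$ depend continuously on $h$. Continuity, (i), and (ii) now follow from \eqref{KK} and the resolvent identity for $1-\NN_{h,u}$.

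Part (iii) is clear for translations. For $V=e^{i(\eta x+\gamma)}$, the isometry $v\mapsto e^{i\eta(x-s)+i\gamma}v$ of $\Y$ conjugates $\NN_{h,u}$ to $\NN_{h,Vu}$. It maps each $v_\xi$ to its counterpart for $Vu$, and the factor $e^{-i\eta s}$ cancels in $\KK$.

Finally, \eqref{duh} shows that $\|v_\xi(\cdot,x)\|_{L^2_s}\to0$ as $x\to-\infty$. So (iv) follows from the first inequality in \eqref{KK} and dominated convergence.
\end{proof}

By the \emph{depth flow}, we mean the equation
\begin{equation}\label{ODE}
\partial_hu=K_h(u)u,\qquad u(h_0)=u_0\in\OO,\qquad h_0\in[0,h_*].
\end{equation}
We interpret it in integral form, so that the value of $K_h$ at $h=0$ plays no role.

\begin{lemma}\label{LEM:local}
The problem \eqref{ODE} has a unique local solution, and the length of its interval of existence depends only on upper bounds for $\|u_0\|$ and $\Lambda(h_0,u_0)$. The mass is conserved. The local flow is real-analytic in $u_0$ and commutes with the operators $V$ of Lemma~\ref{LEM:K}\,\textup{(iii)}. If $u_0\in H^1$, then $h\mapsto u(h)\in H^1$ is continuous, and it is $C^1$ for $h>0$.
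\end{lemma}

\begin{proof}
The vector field $Y_h(u)=K_h(u)u$ is built from bounded real-multilinear maps and the inverse of $1-\NN_{h,u}$. Recall that $\NN_{h,u}$ is a quadratic polynomial in $u$ and is Lipschitz in $h$, down to $h=0$. We complexify the real spaces involved and expand the inverse in a Neumann series around $(h_0,u_0)$. This shows that, for $|h-h_0|\le r$, the map $Y_h$ extends to a holomorphic map bounded by $C$ on the complex ball of radius $r$ around $u_0$. Here $r$ and $C$ depend only on the stated bounds.

Picard iteration now gives a local flow which is analytic in the data. Skew-adjointness gives conservation of mass, and Lemma~\ref{LEM:K}\,(iii) gives the symmetries. If $u_0\in H^1$, we may differentiate the translation symmetry. This shows that $\dx u$ belongs to $L^2$ and solves the linearised equation $\partial_h(\dx u)=dY_h(u)[\dx u]$, which gives the last claim.
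\end{proof}

Given a solution $u$ of \eqref{ODE}, let $U(h)$ be the unitary solution of
\begin{equation}\label{U}
\partial_hU=K_h(u(h))\,U,\qquad U(h_0)=1 .
\end{equation}
Then $u(h)=U(h)u_0$.

\subsection{Isospectrality}

The next proposition is the algebraic core of the paper.

\begin{proposition}\label{PROP:iso}
Let $u$ solve \eqref{ODE} with $u_0\in\OO\cap H^1$. Then $(h_0,u_0)\simeq(h,u(h))$ throughout the interval of existence, and the equivalence is realised by $U(h)$.
\end{proposition}

\begin{proof}
Fix $h>0$, and abbreviate $u=u(h)$, $L=L_{h,u}$, and $K=K_h(u)$. Identities involving $D$ or $L$ are understood as identities between forms on $H^1$.

\step{1}{A differential identity in $s$.}
Fix $\xi$ and let $v(s)=v_\xi(s)=e^{-isB_{h,u}}(e^{i\xi x}u)$. This function is continuous in $H^1$ and $C^1$ in $L^2$. Introduce the self-adjoint operator $T(s)=v\ta\cj v$ and the two functions
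\[
w=T(s)u,\qquad\chi=u\,\ta(\cj uv).
\]
Since $\partial_sv=-\dx v-i\be\chi$, we have
\[
\partial_sT=-i[D,T]-i\be\,\chi\ta\cj v+i\be\,v\ta\cj\chi .
\]
For $\psi\in H^1$, we apply \eqref{fay} with $f=\cj vu$ and $g=\cj u\psi$, and multiply by $v$. This gives the first of the operator identities
\[
T\circ(u\Pi\cj u)=w\Pi\cj u+v\ta\cj\chi,\qquad(u\Pi\cj u)\circ T=u\Pi\cj w+\chi\ta\cj v,
\]
and the second is its adjoint. When we add $i[L,T]=i[D,T]+i\be[u\Pi\cj u,T]$ to $\partial_sT$, the terms containing $\chi$ cancel. We are left with
\begin{equation}\label{key}
\partial_sT+i[L,T]=i\be\big(u\Pi\cj w-w\Pi\cj u\big).
\end{equation}

\step{2}{Integration in $s$ and $\xi$.}
For $f_1,f_2\in L^2$, we have
\[
\int_0^\infty|\jb{f_1,T(s)f_2}|\,ds\le\|v\|_\Y^2\|f_1\|\|f_2\| .
\]
Test \eqref{key} against $\psi_1,\psi_2\in H^1$. Every term except $\partial_sT$ is then of the form $\jb{f_1,T(s)f_2}$ with fixed $f_1,f_2\in L^2$. For example,
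\[
\jb{\psi_1,w\Pi(\cj u\psi_2)}=\big\langle\psi_1\cj{\Pi(\cj u\psi_2)},\,T(s)u\big\rangle .
\]
Thus $\jb{\psi_1,T(s)\psi_2}$ and its derivative are integrable, and it tends to zero as $s\to\infty$. At $s=0$, we have $T(0)=u\,\ta_h(D-\xi)\,\cj u$.

We integrate \eqref{key} against $\mu\,ds\,\ta_h'(\xi)\,d\xi$. Recalling \eqref{K} and writing $\dot u=Ku$, we obtain
\[
[K,L]=\mu u\,(\ta_h*\ta_h')(D)\,\cj u+\mu\dot u\Gamma_h\cj u+\mu u\Gamma_h\cj{\dot u}.
\]
By Lemma~\ref{LEM:id}\,(ii) and Lemma~\ref{LEM:local}, the right-hand side is the derivative, in operator norm, of $h\mapsto L_{h,u(h)}-D$.

\step{3}{Conclusion.}
By Duhamel's formula,
\[
\tfrac d{dh}e^{-isL}=-i\int_0^se^{-i(s-s')L}[K,L]e^{-is'L}\,ds'=[K,e^{-isL}].
\]
Hence $U^*e^{-isL}U$ is constant for $h>0$, and it is norm continuous at $h=0$. This shows that $L_{h,u(h)}=U(h)L_{h_0,u_0}U(h)^*$. Finally, $\partial_hU^*=-U^*K$, and so
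\[
\|(U(h)-1)\tau_{-s}f\|=\|(U(h)^*-1)\tau_{-s}f\|\le\Big|\int_{h_0}^h\|K_{h'}(u(h'))\tau_{-s}f\|\,dh'\Big| .
\]
This tends to zero as $s\to\infty$, by Lemma~\ref{LEM:K}\,(iv) and dominated convergence.
\end{proof}

\subsection{Global existence in the depth}

We first record a consequence of Lemma~\ref{LEM:K} and Gronwall's inequality. Suppose that $u_1,u_2$ solve \eqref{ODE} on $[0,h_*]$, with $\|u_j\|^2\le M$ and $\Lambda(h,u_j(h))\le\Lambda_0$. Then
\begin{equation}\label{gron}
\|u_1(h)-u_2(h)\|\les_{M,\Lambda_0}\|u_1(h')-u_2(h')\|\quad\text{for all }h,h'\in[0,h_*].
\end{equation}

\begin{proposition}\label{PROP:global}
Let $Q$ be admissible. For all $h_0\in[0,h_*]$ and $u_0\in Q$, the solution of \eqref{ODE} exists on $[0,h_*]$ and satisfies $\Lambda(h,u(h))\le C_Q$.
\end{proposition}

\begin{proof}
There are $M$ and $\delta$ such that \eqref{coercive} holds for all $u\in Q$ and $h\in[0,h_*]$. By conservation of mass, it continues to hold along the depth flow.

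Assume first that $u_0\in Q\cap H^1$. Equicontinuity and Proposition~\ref{PROP:smooth} give $\Lambda(h_0,u_0)\les_Q1$. By Lemma~\ref{LEM:short} and \eqref{LB}, for $s>0$,
\[
\|e^{-isL_{h_0,u_0}}u_0-u_0\|\le\|\tau_su_0-u_0\|+C_Q\big(m_{u_0}(s)+s\big).
\]
The right-hand side tends to zero with $s$, uniformly in $u_0$ and $h_0$. The left-hand side is even in $s$, and by Proposition~\ref{PROP:iso} it is conserved by the depth flow. Using \eqref{LB} again, we see that $u(h)$ satisfies \eqref{omega} throughout its interval of existence, with $\omega$ depending only on $Q$.

Let $h_1=(2|\mu|M)^{-1}$. For $h\le h_1$, we have $\Lambda(h,u(h))\le2$. For $h\ge h_1$, Lemma~\ref{LEM:conc} provides $\ell=\ell(Q)>0$ such that $|\be|\sqrt M\,m_{u(h)}(\ell)\le\frac12$, and \eqref{Lambda} gives $\Lambda(h,u(h))\le C_Q$. By Lemma~\ref{LEM:local}, the solution extends to $[0,h_*]$.

For general $u_0\in Q$, consider the truncations $\ind_{[-N,N]}(D)u_0$. As $N$ and $u_0$ vary, they form an admissible subset of $H^1$. By \eqref{gron}, the corresponding solutions converge in $C([0,h_*];L^2)$ as $N\to\infty$. The limit has mass $\|u_0\|^2$, so it takes values in $\OO$. It obeys the same bound on $\Lambda$ by continuity, and it solves \eqref{ODE} by Lemma~\ref{LEM:K}\,(ii).
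\end{proof}

We can now define
\[
\Phi(q):=u(h_*),\qquad\text{where $u$ solves \eqref{ODE} with }u(0)=q .
\]
By Lemma~\ref{LEM:local} and Proposition~\ref{PROP:global}, $\Phi$ is a real-analytic diffeomorphism of $\OO$. Its inverse is the flow from $h_*$ to $0$.

\section{The conjugacy}

\subsection{A rigidity lemma}

At depth zero, the relation $\simeq$ determines small potentials.

\begin{lemma}\label{LEM:rigid}
Let $q_1,q_2\in H^1\cap L^1$ satisfy $|\mu|\|q_j\|_{L^1}^2<2$. If $(0,q_1)\simeq(0,q_2)$, then $q_1=q_2$.
\end{lemma}

\begin{proof}
Let $U$ be as in Definition~\ref{DEF:sim}, and set
\[
A_j=L_{0,q_j}+\tfrac{i\mu}4q_j\jb{q_j,\cdot\,}=D+R_j,\qquad R_jf(x)=\tfrac{i\mu}2q_j(x)\int_{-\infty}^x\cj{q_j}f\,dy .
\]
Then $UA_1=A_2U$. Fix $x_0\in\R$. Let $f,g\in L^2$ be supported in $[x_0,\infty)$ and $(-\infty,x_0]$, respectively, and put
\[
f_s=\tau_se^{isA_1}f,\qquad g_s=\tau_se^{isA_2^*}g .
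\]
We have $\partial_sf_s=i(\tau_sR_1\tau_{-s})f_s$, and $\tau_sR_1\tau_{-s}$ is a bounded operator whose kernel vanishes for $x<y$. Hence $f_s$ is supported in $[x_0,\infty)$. Likewise, $g_s$ is supported in $(-\infty,x_0]$.

We claim that $f_s$ and $g_s$ converge in $L^2$ as $s\to\infty$. The operators $R_j$ and $R_j^*$ map $\Y$ to $\ZZ$ with norm at most $\frac{|\mu|}2\|q_j\|_{L^1}^2<1$. We apply \eqref{duh}, after the reflection $x\mapsto-x$, to the Duhamel equation for $w(s)=e^{isA_1}f$. The Neumann series shows that $w\in\Y$. Therefore, by \eqref{duh} again,
\[
\|f_{s_2}-f_{s_1}\|\le\|\ind_{[s_1,s_2]}(s)R_1w\|_\ZZ\to0\quad\text{as }s_1,s_2\to\infty .
\]
The same argument applies to $g_s$. Since $U=e^{-isA_2}Ue^{isA_1}$, and the limits have disjoint supports,
\[
\jb{g,Uf}=\jb{g_s,\tau_sU\tau_{-s}f_s}\to\jb{g_\infty,f_\infty}=0 .
\]

Thus $U$ preserves $L^2([x_0,\infty))$ for every $x_0$. Exchanging $q_1$ and $q_2$, we see that $U^*$ does too. So $U$ commutes with every $\ind_{[x_0,\infty)}$, and is therefore a multiplication operator. Together with $q_2=Uq_1$, this gives $UR_1U^*=R_2$, and hence $UDU^*=D$. It follows that $U=\tau_sU\tau_{-s}$ for all $s$. Letting $s\to\infty$, we conclude that $U=1$.
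\end{proof}

\subsection{Proof of Theorem~\ref{THM:main}}

We prove (i), (iii), and (iv) first, since they are needed for (ii).

\step{1}{Symmetries and regularity.}
Conservation of mass and the symmetries come from Lemma~\ref{LEM:local}. A function $q$ lies in $H^k$ if and only if $y\mapsto\tau_yq\in L^2$ is $C^k$. Since $\tau_y\Phi(q)=\Phi(\tau_yq)$, the map $\Phi$ preserves $H^k$. By the chain rule, $\dx^k\Phi(q)$ is a finite sum of terms
\[
d^j\Phi(q)[\dx^{k_1}q,\dots,\dx^{k_j}q],\qquad k_1+\dots+k_j=k .
\]
Hence $\Phi$ is real-analytic on $\OO\cap H^k$. Using modulations in place of translations, we see that $\Phi$ preserves $\jb x^{-k}L^2$, and therefore also $\mathcal S(\R)$. The same holds for $\Phi^{-1}$. This proves (i).

\step{2}{Comparison of norms.}
Proposition~\ref{PROP:global} and \eqref{gron} show that $\Phi^{\pm1}$ are Lipschitz on an admissible set $Q$. By Lemma~\ref{LEM:K}\,(iii), we may also apply \eqref{gron} to a trajectory and any of its translates or modulations. Thus, for $q\in Q$ and $u=\Phi^{\pm1}(q)$,
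\[
\|\tau_yu-u\|\sim_Q\|\tau_yq-q\|,\qquad\|e^{i\eta x}u-u\|\sim_Q\|e^{i\eta x}q-q\| ,
\]
uniformly in $y$ and $\eta$. The first relation shows that $\Phi^{\pm1}(Q)$ is admissible. It also gives the equivalence of the $H^s$ norms, through their characterisation by differences. The second gives $\|xu\|\sim_Q\|xq\|$.

By Lemma~\ref{LEM:K}\,(i), the Dyson series for \eqref{U} shows that $U(h)$ and its inverse are bounded on $L^p$, with norms depending only on $Q$ and $p$. This proves (iii).

If $|\mu|h_*\|q\|^2\le\frac12$, then $\Lambda\le2$ along the whole trajectory, and so $\|\partial_hu\|\le4|\mu|\|q\|^3$. This proves (iv). It also shows that the constants above are uniform on this ball.

\step{3}{Small Schwartz data.}
Let $q_0\in\mathcal S(\R)$ with $\|\jb xq_0\|$ sufficiently small. Let $q$ solve NLS with data $q_0$, and let $u$ solve INLS at depth $h_*$ with data $\Phi(q_0)\in\mathcal S(\R)$. Both belong to $C([0,T];H^\infty)$ for some $T>0$. By Proposition~\ref{PROP:iso}, $(0,q_0)\simeq(h_*,\Phi(q_0))$. Applying Lemma~\ref{LEM:time} and then Proposition~\ref{PROP:iso} again, we find
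\[
(0,q(t))\simeq(h_*,u(t))\simeq\big(0,\Phi^{-1}(u(t))\big).
\]

Smooth solutions of \eqref{family} satisfy $\dt|u|^2=\dx\big(2\im(\cj u\dx u)+\be|u|^4\big)$. Integrating against $\min(\jb x,R)^2$ and letting $R\to\infty$ gives $\|\jb xu(t)\|\le\|\jb xu(0)\|+O(t)$, and similarly for $q$. By Step~2, both $q(t)$ and $\Phi^{-1}(u(t))$ are small in $\jb x^{-1}L^2\subset L^1$ when $t$ is small. Lemma~\ref{LEM:rigid} now gives $u(t)=\Phi(q(t))$. Differentiating at $t=0$, we obtain
\begin{equation}\label{push}
N_{h_*}(\Phi(q_0))=d\Phi(q_0)[N_0(q_0)] .
\end{equation}

\step{4}{Large data.}
Each $N_h$ is a continuous real polynomial from $H^2$ to $L^2$. By Step~1, both sides of \eqref{push} are real-analytic functions of $q_0\in\OO\cap H^2$ with values in $L^2$. Given any $q_0\in\OO\cap\mathcal S(\R)$, the segment $\{\lambda q_0:0\le\lambda\le1\}$ lies in $\OO$, and \eqref{push} holds on it for small $\lambda$. By analyticity, it holds at $\lambda=1$. By density, \eqref{push} holds on all of $\OO\cap H^2$.

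Finally, if $q$ is as in (ii) and $u=\Phi(q)$, then $u\in C(I;H^2)\cap C^1(I;L^2)$ and
\[
\dt u-N_{h_*}(u)=d\Phi(q)\big[\dt q-N_0(q)\big].
\]
Since $d\Phi(q)$ is invertible, (ii) follows. \qed

\section{Global dynamics}

\subsection{Well-posedness and the shallow-water limit}

\begin{proof}[Proof of Theorem~\ref{THM:GWP}]
A solution of INLS in $C(\R;H^2)$ is $C^1$ in $L^2$ and conserves mass, so it stays in $\OO$. Part (i) thus follows from Theorem~\ref{THM:main} and the corresponding properties of $S_0(t)$. For the Lipschitz bound, note that $\Phi$ is Lipschitz in a neighbourhood of the compact set $\{S_0(t)q_0:|t|\le T\}$.

For (ii), let $q(t)=S_0(t)q_0$ with $q_0\in H^\infty$. Lemma~\ref{LEM:time}\,(i) and \eqref{LB} at $h=0$ give
\[
\|\tau_yq(t)-q(t)\|\le\|\tau_yq_0-q_0\|+\tfrac12|\mu||y|\|q_0\|^3\quad\text{for all }t,y\in\R .
\]
This extends to $q_0\in L^2$ by continuity. It shows that the NLS orbits of an admissible set form an admissible set, and that $\|q(t)\|_{H^s}\les(1+\|q_0\|^2)\|q_0\|_{H^s}$ for $0\le s\le1$. Now apply Theorem~\ref{THM:main}\,(iii).

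Ifrim--Tataru \cite[Theorem~2]{IT} proved that $\|S_0(t)q_0\|_{L^6_{t,x}(\R^2)}\les\|q_0\|$ for all $q_0\in L^2$ when $\mu>0$. Part (iii) follows from this, the admissibility of the orbits, and Theorem~\ref{THM:main}\,(iii) with $p=6$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM:shallow}]
Take $q_h(t)=\Phi^{-1}(u_h(t))$ and apply Theorem~\ref{THM:main}\,(iv) at each time. The last claim follows because $\|q_h(0)-u_0\|=O(h)$ and the NLS flow is Lipschitz from bounded subsets of $L^2$ to $C([-T,T];L^2)$.
\end{proof}

\subsection{Long-time asymptotics}

In this subsection, $\mu>0$. We first show that on dispersed states, the depth flow is approximately a rotation of the phase. Given $t>0$ and $b\in H^1$, let
\[
\varphi_h(x)=\mu h\int_0^\infty k_h\big(-\tfrac s{2t}\big)|b(x-s)|^2\,ds .
\]
Note that $\varphi_h$ depends only on $|b|$, and that $\|\dx\varphi_h\|_{L^\infty}\le2\be\|b\|\|b'\|$.

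\begin{lemma}\label{LEM:chirp}
Let $u=e^{-\frac{ix^2}{4t}}b$, where $\|b\|^2\le M$ and $\|b'\|\le M$. Then, uniformly for $t>0$ and $0<h\le h_*$,
\[
\Lambda(h,u)\les_M1\qquad\text{and}\qquad\|K_h(u)u+i(\partial_h\varphi_h)u\|\les_M\|b'\| .
\]
\end{lemma}

\begin{proof}
The bound on $\Lambda$ follows from \eqref{Lambda}, since $m_u(\ell)\le\sqrt\ell\,\|b\|_{L^\infty}$. Fix $\xi$, and put $g=e^{i\xi x}u$ and $\eta(s)=\xi+\frac s{2t}$. We compare $v_\xi$ with
\[
\wt v(s,x)=g(x-s)e^{-i\Theta(s,x)},\qquad\Theta(s,x)=\be\int_0^s|b(x-s+s')|^2\,\ta_h(\eta(s'))\,ds' .
\]
This function satisfies $\wt v(0)=g$, $\|\wt v\|_\Y=\|b\|$, and
\[
(\partial_s+\dx)\wt v=-i\be\,\ta_h(\eta(s))\,|u|^2\,\wt v .
\]
The quadratic phases cancel in the product $\cj u\wt v$. Indeed,
\[
\cj u\,\wt v=e^{i\eta(s)x}\zeta(s,x),\qquad\zeta=c(s)\,\cj{b(x)}\,b(x-s)\,e^{-i\Theta},\qquad|c(s)|=1 .
\]
Since $|\dx\Theta|\le2\be\|b\|\|b'\|$, we have $\|\dx\zeta\|_{L^2_{s,x}}\les_M\|b'\|$. As $\ta_h'\le\frac h2$, Plancherel's theorem gives
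\begin{equation}\label{freeze}
\big\|[\ta-\ta_h(\eta(s))](\cj u\,\wt v)\big\|_{L^2_{s,x}}+\big\|[\ta-\ta_h(-\eta(s))](u\,\cj{\wt v})\big\|_{L^2_{s,x}}\les_M\|b'\| .
\end{equation}

The bound on the first term in \eqref{freeze} shows that $\|(1-\NN_{h,u})\wt v-\tau_sg\|_\Y\les_M\|b'\|$. Hence $\|v_\xi-\wt v\|_\Y\les_M\|b'\|$. Using \eqref{KK} and the bound on the second term, we get
\[
\Big\|\KK[v_\xi,v_\xi]u-u\int_0^\infty\ta_h\big(-\xi-\tfrac s{2t}\big)|b(\cdot-s)|^2\,ds\Big\|\les_M\|b'\| ,
\]
uniformly in $\xi$. To conclude, we integrate against $-i\mu\,\ta_h'(\xi)\,d\xi$ and use Lemma~\ref{LEM:id}\,(ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM:scat}]
Let $q(t)=\Phi^{-1}(u(t))$. By Theorem~\ref{THM:main}, $q(0)\in H^1\cap\jb x^{-1}L^2$. The function $\sqrt{\mu/2}\,\cj q$ solves the defocusing NLS in the normalisation of Deift--Zhou. Their result \cite[Theorem~1.10]{DZ} states that, for $0<\kappa<\frac14$ and uniformly in $x$,
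\begin{equation}\label{DZ}
q(t,x)=t^{-\frac12}e^{-\frac{ix^2}{4t}}\alpha_0\big(\tfrac xt\big)e^{i\mu|\alpha_0(\frac xt)|^2\log t}+O(t^{-\frac12-\kappa})\quad\text{as }t\to\infty .
\end{equation}
Here $\mu|\alpha_0(y)|^2=-\frac1{2\pi}\log(1-|r(\frac y2)|^2)$, and the reflection coefficient satisfies $r\in H^1$ and $\|r\|_{L^\infty}<1$. In particular, $|\alpha_0|^2\in H^1$.

It follows that $\|q(t)\|_{L^p}\les t^{\frac1p-\frac12}$ for $t\geq 1$. The orbit of $q$ is admissible, so Theorem~\ref{THM:main}\,(iii) gives the same bound for $u$.

The error in \eqref{DZ} tends to zero in $L^2(|x|\le Rt)$ for each $R$. The trace formula for NLS \cite{FT} states that $\|\alpha_0\|=\|q(0)\|$. By conservation of mass, the error therefore tends to zero in $L^2(\R)$.

Let $\alpha_t=\ind_{[-\sqrt t,\sqrt t]}(D)\alpha_0$, and define
\[
b_t(x)=t^{-\frac12}\alpha_t\big(\tfrac xt\big)e^{i\mu|\alpha_0(\frac xt)|^2\log t},\qquad\wt q_t=e^{-\frac{ix^2}{4t}}b_t .
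\]
Then $\|q(t)-\wt q_t\|\to0$ and $\|b_t'\|\les t^{-\frac12}\log t\to0$. Let $\varphi_h$ be the phase associated with $b_t$, and set $\wt u_t(h)=e^{-i\varphi_h}\wt q_t$. The function $e^{-i\varphi_h}b_t$ has the same modulus as $b_t$, and its derivative is $O(\|b_t'\|)$ in $L^2$. By Lemma~\ref{LEM:chirp}, for large $t$,
\[
\Lambda(h,\wt u_t(h))\les1,\qquad\|\partial_h\wt u_t-K_h(\wt u_t)\wt u_t\|\les\|b_t'\| .
\]
By Proposition~\ref{PROP:global}, $\Lambda$ is also bounded, uniformly in $t$, along the exact depth flow from $q(t)$ to $u(t)$. Lemma~\ref{LEM:K} and Gronwall's inequality then give
\[
\|u(t)-e^{-i\varphi_{h_*}}\wt q_t\|\les\|q(t)-\wt q_t\|+\|b_t'\|\to0 .
\]
Finally,
\[
\varphi_{h_*}(ty)=\mu h_*\int_{-\infty}^yk_{h_*}\big(\tfrac{y'-y}2\big)|\alpha_t(y')|^2\,dy' .
\]
Since $\alpha_t\to\alpha_0$ in $L^2$, this converges uniformly in $y$ to the phase in \eqref{profile}. This proves \eqref{scat}.
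\end{proof}

\end{document}
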